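\documentclass{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\newcommand{\cx}{{\mathbb C}}
\newcommand{\oR}{{\mathbb R}}
\newcommand{\oT}{{\mathbb T}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\rank}{\operatorname{rank}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Slices, harmonic forms on bow varieties, and free fermions]{Hyperk\"ahler slices, $L^2$ harmonic forms on bow varieties, and free fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We compute the space of $L^2$ harmonic forms on the smooth Cherkis bow varieties of finite and affine type $A$, equipped with their natural hyperk\"ahler metrics of Taub-NUT type. It is concentrated in the middle degree and its dimension is the number of torus-fixed points. Consequently, the harmonic forms on the noncommutative moduli spaces of $U(l)$-instantons on the $k$-centred Taub-NUT space are counted by the partition function of $kl$ free chiral fermions, as predicted by string dualities. The proof uses hyperk\"ahler slices as scaling models at infinity, together with a localisation theorem for hyperk\"ahler manifolds which have a Killing field of bounded length.
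\end{abstract}

\maketitle

\th@ispagestyle{empty}

Solutions to Nahm's equations on $(0,1]$ with a prescribed pole at $0$ form a hyperk\"ahler manifold, biholomorphic to the product of a complex reductive group and a Slodowy slice \cite{Bie1}. Bielawski \cite{Bie2} proved that this manifold is complete and used it as a finite-dimensional building block: attaching it to flat spaces or to adjoint orbits gives complete metrics of Taub-NUT type, whose complex geometry can be read off from the characteristic polynomial of the matrix in the slice. Here we apply this idea to a problem in Hodge theory.
\par
Arranging such slices and flat spaces along a circle produces the {\em bow varieties} of Cherkis \cite{Ch,NT}. With $l$ slices and $k$ flat spaces they are moduli spaces of $U(l)$-instantons on the $k$-centred Taub-NUT space \cite{Ch,CLS}. A generic level of the moment map gives the noncommutative versions of these moduli spaces, which are smooth and complete. Dijkgraaf, Hollands, Su{\l}kowski and Vafa \cite{DHSV} derived from string dualities that maximally supersymmetric $U(l)$ gauge theory on this Taub-NUT space is described by $kl$ free chiral fermions. The states of the gauge theory are the $L^2$ harmonic forms on the instanton moduli spaces (see Tan \cite{Tan} and Witten \cite{Wi2}, where this is the basis of a geometric Langlands duality for surfaces). The harmonic forms on all the bow varieties together should therefore have the size of a fermionic Fock space.
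\par
The closest rigorous results are the following:
\begin{itemize}
\item Hitchin \cite{Hi} showed that $L^2$ harmonic forms on a large class of hyperk\"ahler quotients lie in the middle degree, and found them in some very symmetric examples, including the Taub-NUT metric;
\item Hausel, Hunsicker and Mazzeo \cite{HHM} computed them for fibred boundary metrics, in particular for ALF gravitational instantons;
\item Carron \cite{Car}, Kottke and Rochon \cite{KR}, and Dimakis and Rochon \cite{DR} proved, in increasing generality, the Vafa-Witten conjecture for Nakajima's quiver varieties. These have maximal volume growth, and the answer is the image of compactly supported cohomology in ordinary cohomology.
\end{itemize}
A general bow variety has collapsing tori at infinity, as well as a hierarchy of asymptotic regions, and none of these results determines its middle $L^2$-cohomology.
\par
We prove the prediction. The slices and flat spaces sit at marked points of a circle, called {\em jumping points} and {\em edges} respectively, and a bow variety $M(r)$ is specified by a rank $r_\sigma\geq 0$ for each arc $\sigma$ between consecutive marked points. Choose a variable $q_\sigma$ for each arc, let $q$ be the product of all of them, and let $q_{ex}$ be the product over the arcs leading, in the positive direction, from an edge $e$ to a jumping point $x$. Writing $\sH$ for the space of $L^2$ harmonic forms, we show that for generic levels
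$$\sum_r \dim\sH\bigl(M(r)\bigr)\prod_\sigma q_\sigma^{r_\sigma}=\prod_{e,x}\,\prod_{j\geq 0}\bigl(1+q_{ex}q^j\bigr)\bigl(1+q_{ex}^{-1}q^{j+1}\bigr).$$
The right-hand side is the character of the Fock space. For example, the Hilbert scheme of $r$ points in $\cx^2$, with its metric of Taub-NUT type, has as many independent $L^2$ harmonic forms as there are partitions of $r$, although no compactly supported class survives in its cohomology. The result also covers the Nahm moduli spaces of singular $U(l)$-monopoles, where the answer is a weight multiplicity of the dual group.
\par
The proof needs neither a compactification nor an asymptotic expansion of the metric. We show that the $L^2$ harmonic forms localise at the zeros of a bounded Killing field, provided that there is a potential and a connection form with suitable growth. To construct these on a bow variety we cut off, at a solution of size $R$, an interval of length $1/R$ next to each jumping point. After rescaling, this piece stays in a compact subset of one of Bielawski's manifolds, where all estimates are automatic.
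\par
Several ingredients are borrowed. The deformation $d-\tau i_X$ is Witten's \cite{Wi1}, and was used on monopole spaces by Stern and Yi \cite{SY}. Our integral identity is a hyperk\"ahler average of the one used by Escobar and Freire \cite{EF}. The idea of exploiting the phases of widely separated clusters goes back to Segal and Selby \cite{SS}. The enumeration of fixed points is due to Nakajima \cite{Nak} and to Rim\'anyi and Shou \cite{RS}.
\par
Section \ref{bows} recalls slices and bow varieties and states the main theorem. The localisation theorem is proved in section \ref{local}, and its hypotheses are verified for bow varieties in section \ref{infinity}. In section \ref{count} we count the fixed points and give examples. The compactness statement mentioned above is proved in the appendix.

\section{Slodowy slices and bow varieties\label{bows}}

For ${\mathfrak u}(r)$-valued functions $T_0,\dots,T_3$ put $\alpha=T_0+iT_1$, $\beta=T_2+iT_3$ and $h=\alpha+\alpha^\ast$. Nahm's equations are
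\begin{equation}\dot\beta+[\alpha,\beta]=0,\qquad \dot h+[\alpha,\alpha^\ast]+[\beta,\beta^\ast]=0,\label{Nahm}\end{equation}
and gauge transformations act by $G\cdot(\alpha,\beta)=(G\alpha G^{-1}-\dot GG^{-1},G\beta G^{-1})$. We write $|A|^2=\tr AA^\ast$ and $|T|^2=|T_1|^2+|T_2|^2+|T_3|^2$.

\subsection{The building blocks}
Let $r_+=r_-+m$ with $m\geq 1$, and $\cx^{r_+}=\cx^{r_-}\oplus\cx^m$. Let $a,b$ be the matrices which vanish on the first summand and act on the standard basis of the second one by
$$ae_j=\Bigl(j-\frac{m+1}{2}\Bigr)e_j,\qquad be_j=\sqrt{j(m-j)}\,e_{j+1}.$$
Then $(a/t,b/t)$ solves \eqref{Nahm}; we call it the {\em model solution}. Let $N$ be the space of solutions on $(0,1]$ which differ from the model by bounded terms, modulo unitary gauge transformations equal to $1$ at both ends. We use the following facts \cite{Bie1,Bie2,Hu}.
\par
The $L^2$-metric on $N$ is complete and hyperk\"ahler, and the topology of $N$ is the quotient of the $L^2$-topology \cite[Appendix]{Bie2}. Gauge transformations at $t=1$ and at $t=0$ give a tri-Hamiltonian action of $U(r_+)\times U(r_-)$. Up to sign, the moment maps are $T_i(1)$ and the limit at $0$ of the upper-left block of $T_i$. This action commutes with an isometric $SU(2)$-action rotating $T_1,T_2,T_3$. Every solution can be written as
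\begin{equation}(\alpha,\beta)=G\cdot(a/t,\,t^{-a}St^{a}),\qquad G(t)=1+O(t),\label{normal}\end{equation}
where $G$ is a complex gauge transformation and $S$ lies in the Slodowy slice, i.e.\ $S-b$ commutes with $b^\ast$. Setting $g=G(1)$, the map to $(g,S)$ is a biholomorphism from $N$ onto the product of $GL(r_+,\cx)$ and the slice. The group acts by $(g,S)\mapsto (g_+gg_-^{-1},g_-Sg_-^{-1})$.
\par
An element of the slice has the form
$$S=\begin{pmatrix} A & ve_m^T\\ e_1w & D\end{pmatrix},$$
where $v$ is a column, $w$ is a row, and $D-b$ is a polynomial in $b^\ast$. The complex moment maps are $gSg^{-1}$ and $A$. If $c$ denotes the product of the nonzero entries of $b$, then the Schur complement formulae give
\begin{gather}\frac{\det(z-S)}{\det(z-A)}=\det(z-D)-c\,w(z-A)^{-1}v,\label{det}\\
\bigl((z-S)^{-1}\bigr)_{11}-(z-A)^{-1}=c\,\frac{\det(z-A)}{\det(z-S)}\,(z-A)^{-1}vw(z-A)^{-1},\label{res}\end{gather}
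where the subscript denotes the upper-left block.
\par
For $m=0$ we let $N$ be the product of the moduli space of regular solutions on $[0,1]$ and the flat space of pairs $(v,w)$. The moment map for $U(r_-)$ is then given by $\beta(0)-vw$ and $h(0)+vv^\ast-w^\ast w$. We put $a=0$, $S=\beta(0)$, $A=S-vw$ and $c=\det(z-D)=1$. Formulae \eqref{normal}--\eqref{res} and the description of the group action remain valid.

\subsection{Bow varieties}
Fix a circle with $k\geq 1$ edges and $l$ jumping points, and ranks $r_\sigma$. At a marked point, subscripts $-$ and $+$ refer to the left and right side. For each edge fix two vectors $\zeta_\pm=(\zeta_\pm^\oR,\zeta_\pm^\cx)\in\oR\times\cx$. A {\em bow solution} consists of a $\mathfrak u(r_\sigma)$-valued solution to \eqref{Nahm} on each arc, together with the following data and conditions.
\begin{itemize}
\item At an edge there are maps $B_1:\cx^{r_+}\to\cx^{r_-}$ and $B_2:\cx^{r_-}\to\cx^{r_+}$ with
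\begin{align*}\beta_-&=B_1B_2+\zeta_-^\cx, & h_-&=B_1B_1^\ast-B_2^\ast B_2+\zeta_-^\oR,\\ \beta_+&=B_2B_1+\zeta_+^\cx, & h_+&=B_1^\ast B_1-B_2B_2^\ast+\zeta_+^\oR.\end{align*}
\item At a jumping point with $r_+\geq r_-$ the solution on the right behaves like an element of $N$ at $t=0$ (including a pair $(v,w)$ if $m=0$). The solution on the left is regular, and the boundary value of $(\beta,h)$ is the $U(r_-)$-moment map described above. If $r_+<r_-$, we impose this after the reflection $t\mapsto -t$, $T_i\mapsto -T_i$.
\end{itemize}
Gauge transformations are unconstrained at the edges, and satisfy $g_+=g_-\oplus 1$ (or its mirror image) at the jumping points. The {\em bow variety} $M=M(r)$ is the space of solutions modulo gauge, with the $L^2$-metric \cite{Ch,NT}.
\par
We call $\zeta$ {\em regular} if the gauge group acts freely. If a nontrivial gauge transformation fixes a solution, then its eigenbundle for an eigenvalue different from $1$ is a summand whose ranks $r'_\sigma$ do not change at the jumping points. Taking traces on this summand gives $\sum_{\rm edges}(r'_-\zeta_--r'_+\zeta_+)=0$. Hence all $\zeta$ outside a finite union of subspaces of codimension $3$ are regular.
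\par
For large $R$, let the {\em layer} at a jumping point be the adjacent interval of length $1/R$ on the side of larger rank (on the right if $m=0$). We call the rest of the arcs the {\em bulk}. The substitution
\begin{equation}T_i(t)=R\,\hat T_i(Rt),\qquad (v,w)=R^{1/2}(\hat v,\hat w)\label{scale}\end{equation}
identifies the moduli space of solutions on a layer with $N$, the metric being multiplied by $R$. By reduction in stages, $M$ is, {\em for every large $R$}, the hyperk\"ahler quotient, by a product of unitary groups, of the product of these rescaled slices, the flat spaces of pairs $(B_1,B_2)$, and the moduli spaces of regular solutions on the bulk. In particular, it is a complete hyperk\"ahler manifold (possibly empty) if $\zeta$ is regular.
\par
A {\em tie} is a monotone path on the circle from an edge to a jumping point. It may run in either direction and may wind around the circle. A {\em tie diagram} is a finite set of distinct ties which together pass $r_\sigma$ times over each arc $\sigma$. Our main result is:

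\begin{theorem} Let $\zeta$ be regular. Then all $L^2$ harmonic forms on the bow variety $M$ have degree $\frac12\dim_\oR M$, and $\dim\sH(M)$ is equal to the number of tie diagrams.\label{main}\end{theorem}

The ties from $e$ to $x$ contribute the monomials $q_{ex}q^j$ and $q_{ex}^{-1}q^{j+1}$, $j\geq 0$, so this gives the product formula in the introduction.

\section{Localisation of $L^2$ harmonic forms\label{local}}

Let $M$ be a hyperk\"ahler manifold with complex structures $I_1,I_2,I_3$, and put $I_0=1$. The {\em quaternionic Hessian} of a function $f$ is the quadratic form
$$Hf(\xi)=\sum_{i=0}^3\nabla^2f(I_i\xi,I_i\xi).$$

\begin{theorem} Let $M$ be a complete hyperk\"ahler manifold of dimension $4n$ with an isometric tri-holomorphic circle action, generated by a vector field $X$. Suppose that there exist a smooth invariant proper function $K:M\to[1,\infty)$, a smooth invariant $1$-form $\theta$, and constants $C$ and $\kappa<6$, such that
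\begin{itemize}
\item[(i)] $HK(\xi)=6|\xi|^2$ and $|dK|^2\leq\kappa K$;
\item[(ii)] $|X|\leq C$;
\item[(iii)] $|\theta|\leq C$, $|d\theta|\leq CK^{-1/2}$, and $\theta(X)=1$ outside a compact set.
\end{itemize}
Then the zero set $Z$ of $X$ is finite, all $L^2$ harmonic forms have degree $2n$, and $\dim\sH(M)=|Z|$.\label{loc}
\end{theorem}

The normalisation is modelled on $K=1+|x|^2$ on $\oR^3\times S^1$, for which $\kappa=4$. The rest of this section is devoted to the proof. We may assume that $n\geq 1$.
\par
The set $Z$ is compact by (iii). Each of its components is a totally geodesic hyperk\"ahler submanifold, and if it had positive dimension, $K$ would be strictly subharmonic on it. Hence $Z$ is finite. The flow of $X$ changes an $L^2$ harmonic form by the differential of a form which is in $L^2$ by (ii). Therefore $L^2$ harmonic forms are invariant, and {\em all forms in this section are real and invariant}. We write $\psi_p$ for the part of $\psi$ of degree $p$, and $\|\psi\|$ for the $L^2$-norm.
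\par
For $0\leq\tau\leq1$ put $d_\tau=d-\tau i_X$ and $D_\tau=d_\tau+d_\tau^\ast$, so that $d_\tau^2=0$. Since $M$ is complete, $D_\tau$ is essentially self-adjoint on compactly supported forms, and $\|D_\tau\psi\|^2=\|d_\tau\psi\|^2+\|d_\tau^\ast\psi\|^2$. If $F$ denotes the exterior multiplication by $dX^\flat$, then
$$D_\tau^2=\Delta-\tau(F+F^\ast)+\tau^2|X|^2.$$
Each $I_i$ acts on forms as an orthogonal algebra automorphism. It commutes with $\Delta$, and it fixes $dX^\flat$ because $X$ is tri-holomorphic. Consequently
\begin{equation}\|D_\tau I_i\psi\|=\|D_\tau\psi\|.\label{susy}\end{equation}

\subsection{A weighted estimate}

\begin{lemma} If $W\geq 0$ is a smooth compactly supported function of $K$, and $\psi$ is a smooth $p$-form, then
$$\int\bigl(6|p-2n|\,W-2|W'||dK|^2\bigr)|\psi|^2\leq\sum_{i=0}^3\int W|dK|\,|\psi|\,\bigl(|dI_i\psi|+|d^\ast I_i\psi|\bigr).$$\label{Poh}
\end{lemma}
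\begin{proof} Let $E_\psi(\xi,\xi')=\langle i_\xi\psi,i_{\xi'}\psi\rangle-\frac12\langle\xi,\xi'\rangle|\psi|^2$. For a compactly supported vector field $V$, we compute $\int\langle L_V\psi,\psi\rangle$ once by Cartan's formula and once in terms of the Levi-Civita connection, and obtain
$$\int\langle i_Vd\psi,\psi\rangle+\langle i_V\psi,d^\ast\psi\rangle=\int\langle E_\psi,\nabla V\rangle.$$
Take $V=W\nabla K$, so that $\nabla V=W\nabla^2K+W'dK\otimes dK$, and add the identities for the four forms $I_i\psi$. By (i), the first term contributes $6W\tr E_\psi=6(p-2n)W|\psi|^2$. The second one contributes at most $2|W'||dK|^2|\psi|^2$ in absolute value, since $|E_\psi(\xi,\xi)|\leq\frac12|\xi|^2|\psi|^2$.
\end{proof}

Fix a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. If $\psi$ is an $L^2$ harmonic $p$-form, then the right-hand side in the lemma vanishes. Taking $W=\chi(K/R^2)$ and letting $R\to\infty$ shows that $\psi=0$ unless $p=2n$. It remains to compute $\dim\sH(M)$.
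\par
Choose $\delta\in(0,1)$ with $2\kappa\delta<6-\kappa$, and put $w_p=\frac12|p-2n|+\delta$. Then
\begin{equation}6|p-2n|-2\kappa w_p>0\quad\text{for } p\neq 2n.\label{room}\end{equation}

\begin{lemma} There is a constant $C$ with the following property. Let $\tau\in(0,1]$, $R\geq 0$, and $y=\tau(K+R^2)^{1/2}$. Then every smooth $\psi$ in the domain of $D_\tau$ satisfies
$$\sum_p\|y^{-w_p}\psi_p\|\leq C\Bigl(\|y^{-\delta}\psi_{2n}\|+\|\psi\|+(\inf y)^{-n}\tau^{-1}\|D_\tau\psi\|\Bigr).$$\label{weight}
\end{lemma}
\begin{proof} Denote the expression in brackets by $B$. For $0<\eta\leq\frac12$ put $\chi_\eta=\chi(y/\eta)$ and $A_p=\|\chi_\eta y^{-w_p}\psi_p\|$. In this proof only the constants $C_\eta$ depend on $\eta$. Let $p\neq 2n$ and apply Lemma \ref{Poh} to $\psi_p$ and $W=\chi_\eta^2y^{-2w_p}$. We have $|W'||dK|^2\leq\kappa w_pW+C_\eta$ and $\tau|dK|\leq Cy$. Moreover
$$|dI_i\psi_p|+|d^\ast I_i\psi_p|\leq C\tau\bigl(|\psi_{p+2}|+|\psi_{p-2}|\bigr)+|d_\tau I_i\psi|+|d_\tau^\ast I_i\psi|.$$
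Using \eqref{susy}, \eqref{room} and the Cauchy-Schwarz inequality, we get
$$A_p\leq C\|\chi_\eta y^{1-w_p}\psi_{p-2}\|+C\|\chi_\eta y^{1-w_p}\psi_{p+2}\|+C_\eta B.$$
Consider a neighbouring degree $p'=p\pm2$. If $p'$ is strictly closer to $2n$ than $p$ is, then $w_{p'}=w_p-1$ and the corresponding norm is $A_{p'}$. Otherwise $w_{p'}\geq w_p$, and this norm is at most $2\eta A_{p'}$. Since $A_{2n}\leq B$, induction on $|p-2n|$ yields $\sum A_p\leq C\eta\sum A_p+C_\eta B$. We now fix $\eta$ with $C\eta\leq\frac12$. On the set where $\chi_\eta\neq1$ the weights are bounded by $C_\eta$, and the lemma follows.
\end{proof}

\subsection{The operator $D_\tau$ for $\tau>0$}
For a $1$-form $\vartheta$ define
\begin{equation}\Phi(\vartheta)=\bigl(1-\vartheta(X)+\tau^{-1}d\vartheta\bigr)^{2n+1}=1+\tau^{-1}d_\tau\gamma,\quad \gamma=\vartheta\wedge\sum_{j=0}^{2n}(1+\tau^{-1}d_\tau\vartheta)^j.\label{Phi}\end{equation}
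This form is $d_\tau$-closed and, for degree reasons, it vanishes wherever $\vartheta(X)=1$. We shall also use the localisation formula \cite{AB,BV}: there are nonzero constants $c_x$, independent of $\tau$, such that every compactly supported $d_\tau$-closed form $\omega$ satisfies
\begin{equation}\int_M\omega=\tau^{-2n}\sum_{x\in Z}c_x\,\omega_0(x).\label{BV}\end{equation}

\begin{lemma} For $\tau>0$ the kernel of $D_\tau$ consists of even forms and has dimension $|Z|$. There is a constant $C$ such that, for all small $\tau>0$,
\begin{equation}\|\psi\|\leq C\|K^{-\delta/2}\psi\|\quad\text{for every }\psi\in\Ker D_\tau.\label{tight}\end{equation}\label{kernel}
\end{lemma}
\begin{proof} Choose disjoint small closed geodesic balls around the points of $Z$. Using $X^\flat/|X|^2$, modify $\theta$ on a compact set to a form $\vartheta$ which vanishes near $Z$ and satisfies $\vartheta(X)=1$ outside the balls. Then $\Phi(\vartheta)=\sum_{x\in Z}\Phi_x$, where $\Phi_x$ is $d_\tau$-closed, supported in the ball around $x$, and equal to $1$ near $x$. The form $\gamma$ in \eqref{Phi} is bounded.
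\par
Let $\psi\in\Ker D_\tau$ with $\psi_0|_Z=0$. By the equivariant Poincar\'e lemma, $\psi=d_\tau\phi$ on slightly larger balls. Hence $\psi$ is the image under $d_\tau$ of the $L^2$-form $\Phi(\vartheta)\wedge\phi-\tau^{-1}\gamma\wedge\psi$, and so $\psi=0$. This applies, in particular, to odd forms. Conversely, let $\psi$ be the projection of $\Phi_x$ onto $\Ker D_\tau$. Then $\psi-\Phi_x$ is an $L^2$-limit of $d_\tau$-exact forms, so that $\int\Phi_{x'}\wedge(\psi-\Phi_x)=0$ for all $x'\in Z$. By \eqref{BV}, $\psi_0|_Z$ is the characteristic function of $x$. This proves the first statement.
\par
On even forms $d_\tau\ast=\ast\, d_\tau^\ast$, so the Hodge star preserves $\Ker D_\tau$. For $\psi\in\Ker D_\tau$ the form $\omega=\psi\wedge\ast\psi$ is therefore $d_\tau$-closed and integrable. Stokes' theorem for integrable forms on a complete manifold and \eqref{Phi} give $\int\omega=\int\Phi(\vartheta)\wedge\omega$. Thus
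\begin{equation}\|\psi\|^2=\tau^{-2n}\sum_{x\in Z}c_x\,\psi_0(x)\,(\ast\psi)_0(x).\label{norm}\end{equation}
The part of $\Phi_x$ of degree $2j$ is $\tau^{-j}$ times a fixed form. Applying \eqref{BV} to $\Phi_x\wedge\psi$, and then Lemma \ref{weight} with $R=0$, we obtain
\begin{align*}\tau^{-n}|\psi_0(x)|&\leq C\sum_p\tau^{(p-2n)/2}\|\psi_p\|_{L^2({\rm ball})}\leq C\tau^\delta\sum_p\|y^{-w_p}\psi_p\|\\ &\leq C\bigl(\|K^{-\delta/2}\psi\|+\tau^\delta\|\psi\|\bigr).\end{align*}
The same bound holds for $\tau^{-n}|(\ast\psi)_0(x)|$. Substituting both into \eqref{norm} proves \eqref{tight}.
\end{proof}

\begin{lemma} There is a constant $c_0>0$ such that, for all small $\tau>0$, we have $\|D_\tau\psi\|\geq c_0\tau\|\psi\|$ for all $\psi$ in the domain of $D_\tau$ which are orthogonal to $\Ker D_\tau$.\label{gap}
\end{lemma}
\begin{proof} The nonzero spectra of $D_\tau^2$ on even and on odd forms coincide, so it is enough to consider odd forms. If the statement fails, there is a sequence of numbers $\tau\to0$ and of smooth compactly supported odd forms $\psi$ with $\|\psi\|=1$ and $\|D_\tau\psi\|=o(\tau)$. Fix $\epsilon\in(0,1)$, and put $R=\epsilon/\tau$ and $\Omega=\{K\leq 2R^2\}$. Since $\psi_{2n}=0$ and $y\geq\epsilon$, Lemma \ref{weight} gives
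$$\limsup\|\psi_p\|_{L^2(\Omega)}\leq C\epsilon^{w_p},$$
with $C$ independent of $\epsilon$.
\par
Let $\vartheta=(1-\chi(K/R^2))\theta$. By (i) and (iii), $|d\vartheta|\leq C\tau/\epsilon$. Hence the form $\gamma$ in \eqref{Phi} is bounded independently of $\tau$, and
$$\langle\Phi(\vartheta)\wedge\psi,\psi\rangle-1=\tau^{-1}\bigl(\langle\gamma\wedge\psi,d_\tau^\ast\psi\rangle+\langle\gamma\wedge d_\tau\psi,\psi\rangle\bigr)\longrightarrow0.$$
On the other hand, $\Phi(\vartheta)$ is supported in $\Omega$ for small $\tau$, and its part of degree $2j$ is bounded by $C\epsilon^{-j}$. Since $w_p+w_{p+2j}\geq j+2\delta$, we conclude that
$$1\leq C\sum_{p,j}\epsilon^{w_p+w_{p+2j}-j}\leq C'\epsilon^{2\delta}.$$
This is false for small $\epsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{loc}}
Choose orthonormal bases of $\Ker D_\tau$ for a sequence $\tau\to0$. Their elements satisfy $\|D_0\psi\|\leq C\tau$. After passing to a subsequence, they converge to $L^2$ harmonic forms, weakly in $L^2$ and strongly on compact sets. As $K$ is proper, they converge in the norm $\|K^{-\delta/2}\psi\|$. By \eqref{tight} the limits are linearly independent, and so $\dim\sH(M)\geq|Z|$.
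\par
Now let $\psi\in\sH(M)$ and write $D_\tau=D_0-\tau L$, where $L=i_X+X^\flat\wedge{}$ is bounded. The form $L\psi$ is odd, hence orthogonal to $\Ker D_0$. For any $\epsilon>0$ we can therefore find a compactly supported $\phi$ with $\|D_0\phi-L\psi\|<\epsilon$. Then
$$\|D_\tau(\psi+\tau\phi)\|\leq\epsilon\tau+\tau^2\|L\phi\|.$$
By Lemma \ref{gap}, the distance from $\psi$ to $\Ker D_\tau$ is at most $\epsilon/c_0+O(\tau)$. Since $\epsilon$ is arbitrary, this distance tends to $0$ with $\tau$. Applying this to a finite orthonormal family in $\sH(M)$ shows that $\dim\sH(M)\leq|Z|$.\hfill$\Box$

\section{Bow varieties at infinity\label{infinity}}

Let $M$ be a bow variety with regular $\zeta$. Constants in this section depend only on the diagram and on a bound for $|\zeta|$.
\par
For each arc choose a real function $\varphi_\sigma$ with integral $1$, supported in the middle third of the arc. The translations $\alpha\mapsto\alpha+iu\varphi_\sigma$, $u\in\oR$, performed on all arcs simultaneously, preserve the equations and the hyperk\"ahler structure. For $u=2\pi$ the translation is a gauge transformation, so we obtain a circle action on $M$. Its generator $X$ satisfies $|X|^2\leq\sum_\sigma r_\sigma\int\varphi_\sigma^2$. This is hypothesis (ii) of Theorem \ref{loc}, and we are going to verify the other two.

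\subsection{The size of a solution}
The coefficients of the polynomials $\tr(\beta+uh-u^2\beta^\ast)^j$ in $u$, $1\leq j\leq r_\sigma$, are constant on each arc. Together they define an $X$-invariant map $P$ from $M$ to a vector space, on which we let $\oR_{>0}$ act with weights $j$. The {\em size} $s$ of a solution is the largest modulus of an eigenvalue of $\beta$, taken over all arcs and all rotations of the triple $(T_1,T_2,T_3)$. It is a continuous function of $P$, homogeneous of degree $1$ and positive for $P\neq0$.

\begin{lemma} If $t$ is at distance $\ell$ from the set of marked points, then $|T(t)|\leq C(s+1/\ell)$.\label{apriori}\end{lemma}
\begin{proof} Let $f=|\beta|^2$. In the gauge $T_0=0$, equations \eqref{Nahm} give $\ddot f=|[\beta,\beta^\ast]|^2+4|[\alpha,\beta]|^2$. A nonzero nilpotent matrix is not normal. By compactness and homogeneity there are, therefore, constants $c_1,C_1>0$ such that $\ddot f\geq c_1f^2$ wherever $f\geq C_1s^2$. For $[t_0,t_1]$ in the interior of an arc, the function
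$$\tilde f=C_1s^2+6c_1^{-1}\bigl((t-t_0)^{-2}+(t_1-t)^{-2}\bigr)$$
has second derivative at most $c_1\tilde f^2$. Hence $f-\tilde f$ has no positive maximum, and $f\leq\tilde f$. The same argument applies to every rotated triple.
\end{proof}

The behaviour at the marked points is controlled by the next result, which is proved in the appendix.

\begin{proposition} Let $Q$ be the space of bow solutions on $[-1,1]$ with a single marked point at $0$ and $\zeta=0$, modulo gauge transformations with arbitrary values at $\pm1$. For every $C$, the subset of $Q$ on which $|T(t)|\leq C/|t|$ for all $t\neq 0$ is compact.\label{compact}\end{proposition}

Fix $R_0\geq 1+|\zeta|$ such that every arc is longer than $3/R_0$.

\begin{corollary} Let $R\geq\max(s,R_0)$. Then the rescaled layers of length $1/R$ lie in fixed compact subsets of the manifolds $N$. Moreover $|T|\leq CR$ on the bulk, and $|B_1|^2+|B_2|^2\leq CR$ at each edge. In particular, $s$ is a proper function on $M$.\label{bounds}\end{corollary}
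\begin{proof} Restrict the solution to the $1/R$-neighbourhood of a marked point. At an edge subtract the scalars $\zeta_\pm$ on the two sides. Now rescale by \eqref{scale}, treating $B_1,B_2$ like $v,w$. By Lemma \ref{apriori} the result satisfies $|T(t)|\leq C/|t|$, so that Proposition \ref{compact} applies. Outside these neighbourhoods we use Lemma \ref{apriori} directly.
\end{proof}

\subsection{The potential}

\begin{lemma} Let $f$ be an invariant function on a hyperk\"ahler manifold with a tri-Hamiltonian group action, and suppose that $Hf(\xi)=6|\xi|^2$. Then the function induced on the hyperk\"ahler quotient, at any level where the action is free, has the same property.\label{quot}\end{lemma}
\begin{proof} For a horizontal vector $\xi$, the two Hessians differ by the value of $df$ on the second fundamental form of the level set at $(\xi,\xi)$. The latter is a linear function of $\nabla^2\mu(\xi,\xi)$, where $\mu$ is the moment map. Each component of $\mu$ is pluriharmonic for one of $I_1,I_2,I_3$, and so $H\mu=0$.
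\end{proof}

The functions $\int|T|^2dt$ on regular Nahm data, $\frac34(|B_1|^2+|B_2|^2)$, and $\frac34(|v|^2+|w|^2)$ are quadratic forms on flat spaces, and they satisfy $Hf(\xi)=6|\xi|^2$. For $m=0$ let $K_N$ be the sum of the first and the last of them.
\par
For $m\geq1$ we need a finite part of $\int_0^1|T|^2dt$. Let $Y_i$ generate the rotations of $N$ about the $i$-th axis, and let $\omega_i$ be the K\"ahler form of $I_i$. The $1$-form $i_{Y_i}\omega_i$ is closed. It vanishes along the orbits of the centre of $U(r_+)$, because $Y_i$ preserves $\tr T_i(1)$. Such an orbit generates $H_1(N,\oR)$, and hence $Y_i$ has a Hamiltonian $f_i$ with respect to $\omega_i$. It is invariant under $U(r_+)\times U(r_-)$. We use the sign convention in which $f_1=\frac12\int(|T_2|^2+|T_3|^2)$ on regular data. By \cite{HKLR}, $f_i$ is a K\"ahler potential for $I_j$, $j\neq i$:
$$\nabla^2f_i(\xi,\xi)+\nabla^2f_i(I_j\xi,I_j\xi)=|\xi|^2.$$
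Thus $K_N=f_1+f_2+f_3$ satisfies $HK_N(\xi)=6|\xi|^2$. We fix the additive constant by requiring that $K_N=-|T(1)|^2$ at the model solution. For $R\geq R_0$ we now define a function on $M$ by
\begin{equation}K=\int_{\rm bulk}|T|^2dt+\frac34\sum_{\rm edges}\bigl(|B_1|^2+|B_2|^2\bigr)+R\sum_{\rm layers}K_N.\label{K}\end{equation}
It does not depend on $R$. Indeed, a layer is, $SU(2)$-equivariantly, the hyperk\"ahler quotient at level $0$ of the product of a shorter layer and a regular interval. The Hamiltonians $f_i$ are therefore additive up to constants, and our normalisation makes the total constant vanish at the model solution.

\begin{proposition} After adding a constant, $K$ is proper, $X$-invariant, bounded above and below by positive multiples of $1+s^2$, and satisfies hypothesis (i) of Theorem \ref{loc} with $\kappa=5$.\label{pot}\end{proposition}
\begin{proof} The invariance is clear, and the equation for $HK$ follows from Lemma \ref{quot}. To estimate $K$ and $dK$ at a given point, use \eqref{K} with $R$ equal to the value of $\max(s,R_0)$ at that point. By Corollary \ref{bounds}, $K_N$ and $dK_N$ are bounded there. Since the metric of a layer is $R$ times that of $N$, the last sum in \eqref{K} and the square of the norm of its differential are both $O(R)$. Passing to the quotient does not increase the norm of a differential, and so
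$$|dK|^2\leq4\int_{\rm bulk}|T|^2dt+\frac94\sum_{\rm edges}\bigl(|B_1|^2+|B_2|^2\bigr)+CR\leq4K+C'R.$$
On the arc where the size is attained we have $|T|\geq s$ everywhere. Together with Corollary \ref{bounds}, this gives $s^2/C-CR\leq K\leq CR^2$. Hence $|dK|^2\leq5K$ and $K\geq 1$ outside a compact set, and everywhere after adding a constant.
\end{proof}

\subsection{The connection form}
The form $\theta$ will measure the phase attached to the large eigenvalues of $\beta$.

\begin{proposition} There is an invariant $1$-form $\theta$ on $M$ and a constant $R_1$ such that $|\theta|\leq C$, $|d\theta|\leq C/(1+s)$, and $\theta(X)=1$ wherever $s\geq R_1$.\label{conn}\end{proposition}
\begin{proof} In the target of $P$, cover the compact set $\{\frac14\leq s\leq\frac12\}$ by finitely many open sets $U\subset\{\frac18<s<1\}$ with the following property. After a rotation depending only on $U$, there is a circle $\Gamma\subset\cx$ centred at $0$ such that the eigenvalues of $\beta$ on all arcs stay at a fixed positive distance from $\Gamma$, and a constant number $\nu\geq1$ of them lie outside $\Gamma$. A rotation is an isometry onto the bow variety with rotated $\zeta$, and it preserves $X$, so we suppress it.
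\par
We first construct a form on the set $\{P\in R\cdot U\}$ for large $R$. Let $f$ be the function equal to $0$ inside $\Gamma$ and to $1$ outside, and let $\Pi=f(\beta/R)$ be the corresponding spectral projection. On the bulk consider the $1$-form
$$\Theta_0=\int_{\rm bulk}\tr(\Pi\,\delta\alpha)\,dt,$$
where $\delta\alpha$ denotes the variation of $\alpha$. By Corollary \ref{bounds}, $\beta/R$ stays in a compact set of matrices with no eigenvalues on $\Gamma$. Hence $|\Pi|\leq C$ and $|\delta\Pi|\leq C|\delta\beta|/R$, which gives $|\Theta_0|\leq C$ and $|d\Theta_0|\leq C/R$.
\par
The form $\Theta_0$ is gauge invariant, but not basic. For an infinitesimal gauge transformation $u$ we have $\delta\alpha=-\dot u-[\alpha,u]$. Since $\Pi$ is parallel, an interval $[t_0,t_1]$ of the bulk contributes $\tr(\Pi u)(t_0)-\tr(\Pi u)(t_1)$. To cancel these terms we need, for each edge and each layer, an invariant $1$-form whose value on $u$ is
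\begin{equation}\tr(\Pi_-u_-)-\tr(\Pi_+u_+),\label{need}\end{equation}
where the subscripts denote the values at the adjacent ends of the bulk.
\par
At an edge put $\hat B_i=R^{-1/2}B_i$. For large $R$ the shifts by $\zeta_\pm^\cx/R$ move no eigenvalue close to $\Gamma$, so that $\Pi_-=f(\hat B_1\hat B_2)$ and $\Pi_+=f(\hat B_2\hat B_1)$. The function $\tilde f(z)=f(z)/z$ is holomorphic off $\Gamma$, and $u$ acts by $\delta B_1=u_-B_1-B_1u_+$. Hence the form
$$\tr\bigl(\tilde f(\hat B_2\hat B_1)\,\hat B_2\,d\hat B_1\bigr)$$
has the value \eqref{need}.
\par
At a layer with $r_+\geq r_-$ we use the coordinates $(g,S)$ on $N$, in which $\Pi_-=f(A)$ and $\Pi_+=f(gSg^{-1})$. Define a column and a row by
$$v_z=(z-A)^{-1}v,\qquad w_z=-\frac{c}{2\pi i}\,\frac{\det(z-A)}{\det(z-S)}\,w(z-A)^{-1}.$$
By \eqref{res}, $f(S)_{11}-f(A)=\oint_\Gamma v_zw_z\,dz$. Consider the invariant form
$$-\tr\bigl(f(S)g^{-1}dg\bigr)-\oint_\Gamma(w_z\,dv_z)\,dz,$$
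where $dv_z$ is the differential on $N$ for fixed $z$. On $u$, the forms $g^{-1}dg$ and $dv_z$ take the values $g^{-1}u_+g-u_-$ and $u_-v_z$. This form therefore has the value \eqref{need}. If $r_+<r_-$, we use its negative.
\par
The forms just constructed do not depend on $R$ and, by Corollary \ref{bounds}, they are evaluated on fixed compact subsets of their domains. As the metrics are multiplied by $R$, these forms have norm $O(R^{-1/2})$ and their differentials have norm $O(R^{-1})$. Adding all of them to $\Theta_0$ gives a basic form. It descends to a form $\Theta$ on $\{P\in R\cdot U\}$ with $|\Theta|\leq C$ and $|d\Theta|\leq C/R$. Since $X$ only changes $\alpha$ in the bulk, $\Theta$ is $X$-invariant and $\Theta(X)=i\sum_\sigma\rank\Pi=i\nu$. Put $\theta_{U,R}=\nu^{-1}\im\Theta$.
\par
The sets $R\cdot U$, with $R$ an integral power of $2$, cover $\{P\neq0\}$ with bounded multiplicity. Choose a subordinate partition of unity $\chi_{U,R}$, compatible with the dilation by $2$. A component of $P$ of weight $j$ equals its average over the middle third of an arc, and so its differential is $O(R^{j-1})$ where $s\leq R$. Hence $|d(\chi_{U,R}\circ P)|\leq C/R$. For large $R_1$ the form
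$$\theta=\sum_U\sum_{R\geq R_1}(\chi_{U,R}\circ P)\,\theta_{U,R}$$
has the required properties.
\end{proof}

Propositions \ref{pot} and \ref{conn} and Theorem \ref{loc} yield:

\begin{corollary} For regular $\zeta$, the field $X$ has finitely many zeros on $M$, all $L^2$ harmonic forms lie in the middle degree, and $\dim\sH(M)$ is the number of zeros.\label{zeros}\end{corollary}

\section{Fixed points and examples\label{count}}

Theorem \ref{main} follows from Corollary \ref{zeros} and the next proposition. The enumeration is that of \cite{Nak,RS}; we include the argument in order to cover all diagrams and all regular levels.

\begin{proposition} For regular $\zeta$, the number of zeros of $X$ equals the number of tie diagrams.\end{proposition}
\begin{proof} The zeros lie in $\{s\leq R_1\}$, and the solutions with $s\leq R_1$ and $\zeta$ in a compact set form a compact set modulo gauge. Near a solution with trivial stabiliser the bow varieties form a smooth family, in which an isolated fixed point of a circle action persists uniquely. The number of zeros is therefore locally constant on the set of regular $\zeta$. This set is connected, so we may assume that the $\zeta^\cx_\pm$ are linearly independent over $\mathbb Q$. Then every solution of the complex equations is stable, and $M$ is the set of these solutions modulo complex gauge transformations \cite{Tak,NT}.
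\par
Let $\oT$ be the torus with one circle for each marked point. At an edge the circle acts on $B_1,B_2$ with weights $1,-1$. At a jumping point it acts by scalars on $\cx^m$, or on $v,w$ with opposite weights if $m=0$. A scalar gauge transformation on each arc shows that $X$ is generated by an element of the Lie algebra of $\oT$. The zero set of $X$ is finite and $\oT$-invariant, so it is equal to $M^\oT$.
\par
At a fixed point the action of $\oT$ is compensated by a unique homomorphism to the gauge group, and the solution splits into weight spaces. The weight is constant along arcs and across jumping points, and at an edge it is shifted by the character of the corresponding circle. Following a weight in this way gives a finitely supported solution on the universal cover of the circle, which we call a strand. At a jumping point $x$, only the weight space for the character of $x$ involves $\cx^m$, $v$ and $w$. These characters are independent. Hence there is one strand for each $x$, continuous at all jumping points except one lift of $x$, and any other strand is continuous at all jumping points.
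\par
Follow a strand from the left, starting at rank zero. At each edge $B_1B_2=\beta_--\zeta_-^\cx$ is invertible, by induction and the independence of the $\zeta^\cx_\pm$. Hence the space on the right is $\im B_2\oplus\Ker B_1$, and $\beta_+$ is the direct sum of a shifted copy of $\beta_-$ and the scalar $\zeta_+^\cx$. Thus $\beta$ is diagonalisable, each edge passed contributes its own eigenvalue with multiplicity equal to the increase in rank, and the data are determined up to a unique isomorphism by the last $\beta$. The same holds from the right, and the two sets of eigenvalues are disjoint. In particular, a strand which is continuous at all jumping points is zero.
\par
In the strand of $x$, the matrices $A$ and $S$ are therefore diagonalisable with disjoint spectra. An eigenvector of $A$ killed by $w$ would be an eigenvector of $S$, so the eigenvalues of $A$ are simple. So are those of $S$: for $m=0$ by symmetry, and for $m\geq1$ because an eigenvector of $S$ cannot have zero $e_m$-component. Conversely, given two disjoint simple spectra, \eqref{det} determines $D$ and the nonzero products $w_jv_j$ in an eigenbasis of $A$. There is then exactly one strand up to isomorphism. The strand of $x$ is thus the same as a finite set of edges in the universal cover, i.e.\ a set of distinct ties ending at $x$, and its ranks count the ties passing over each arc.
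\end{proof}

Suppose now that one arc has rank zero, and cut the circle there. The bow variety is then the Nahm moduli space of $U(l)$-monopoles on $\oR^3$ with $k$ Dirac singularities (cf.\ \cite{CK,NT}). For an edge $e$ and a jumping point $x$ put
\begin{align*}n_e&=r_+-r_-+\#\{\text{jumping points to the left of }e\},\\ m_x&=r_--r_++\#\{\text{edges to the right of }x\}.\end{align*}

\begin{corollary} In this case, for regular $\zeta$, $\dim\sH(M)$ is the multiplicity of the weight $(m_x)$ in the representation $\bigotimes_e\Lambda^{n_e}\cx^l$ of $GL(l,\cx)$.\end{corollary}
\begin{proof} There is now only one possible tie for each pair $(e,x)$. Given a tie diagram, put $\epsilon_{ex}=1$ if $x$ is to the right of $e$ and tied to it, or to the left of $e$ and not tied to it. Otherwise put $\epsilon_{ex}=0$. This identifies tie diagrams with matrices of zeros and ones having row sums $n_e$ and column sums $m_x$, and these label the standard basis of the weight space.
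\end{proof}

This is the answer suggested by the duality between 't Hooft and Wilson operators \cite{KW}.

\begin{example} Let $l=2$, with all $k$ edges and constant rank $r$ on one side of the two jumping points, and rank zero on the other. Each edge is tied to both jumping points or to neither, and so $\dim\sH(M)=\binom kr$. For $r=1$ this is the known result for the $k$-centred Taub-NUT space \cite{HHM}. For $k=1$, $M$ is Bielawski's transverse Hilbert scheme of $r$ points on the Taub-NUT space \cite{Bie2}, which therefore has no nonzero $L^2$ harmonic forms if $r\geq2$.\end{example}

\begin{example} Let $k=l=1$ and let both ranks equal $r$. For generic $\zeta$ with $\zeta^\cx=0$, $M$ is the Hilbert scheme of $r$ points in $\cx^2$ \cite{NT}. By Jacobi's triple product identity, the generating function of $\dim\sH(M)$ is $\prod_{j\geq1}(1-q^j)^{-1}$. In contrast, Nakajima's metric on the reduced Hilbert scheme has a one-dimensional space of $L^2$ harmonic forms for every $r$ \cite{KR}.\end{example}

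\begin{remark} We have not treated levels which are not regular. The bow variety may then have singularities, such as those due to small instantons, and the metric on its smooth part is incomplete.\end{remark}

\appendix
\section{Compactness at a marked point}

We prove Proposition \ref{compact} by rescaling towards the marked point, in the spirit of \cite{Kr}. We may assume that $r_+\geq r_-$ at a jumping point. Let $o$ be the solution which is the model solution for $t>0$ if $0$ is a jumping point with $m\geq1$, and for which all other data vanish.

\begin{lemma} A bow solution on $\oR$ with a single marked point at $0$, $\zeta=0$, and $|T(t)|\leq C/|t|$ is gauge equivalent to $o$.\label{bubble}\end{lemma}
\begin{proof} The characteristic polynomial of $\beta$ and $\tr h$ are constant on each half-line. Hence $\beta$ is nilpotent and $\tr h=0$ on both.
\par
Let $W$ be a subbundle over $\oR\setminus\{0\}$ which is preserved by $\frac d{dt}+\alpha$ and by $\beta$. Let $\pi$ be the orthogonal projection onto $W$, and $\phi=\tr\pi h$. In a unitary frame adapted to $W$ the matrices $\alpha,\beta$ are block upper-triangular, and \eqref{Nahm} gives
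$$\dot\phi=-|\alpha_{12}|^2-|\beta_{12}|^2.$$
Moreover $\phi\to0$ at $\pm\infty$. Therefore, if $\phi(0^-)\geq\phi(0^+)$, then $\phi$ vanishes identically, and $W$ splits off orthogonally on both half-lines. We shall find a chain of subbundles with this property.
\par
At an edge, $B_1B_2$ is nilpotent. There is then a chain of pairs of subspaces $W_\pm\subset\cx^{r_\pm}$, preserved by $B_1$ and $B_2$, whose total dimension increases by one at each step. We extend them by parallel transport. For each pair
$$\phi(0^-)-\phi(0^+)=\bigl(|\pi_-B_1|^2-|B_1\pi_+|^2\bigr)+\bigl(|\pi_+B_2|^2-|B_2\pi_-|^2\bigr),$$
and both brackets are nonnegative. Hence they vanish, which means that $B_1$ and $B_2$ intertwine the projections. The solution is thus a direct sum of solutions of rank one on a single half-line. For these $B_1=B_2=0$, and $T_1,T_2,T_3$ are constant, hence zero.
\par
At a jumping point $A$ and $S$ are nilpotent. By \eqref{det}, $D$ is nilpotent and $wA^jv=0$ for all $j$. Let $F\subset\Ker w$ be the span of the $A^jv$, and choose a complete $A$-invariant flag $(F_j)$ in $\cx^{r_-}$ which passes through $F$. Consider the chain of pairs $(W_-,W_+)$ consisting of $(F_j,F_j)$ for $F_j\subset F$, and of $(F_j,F_j\oplus\cx^m)$ for $F_j\supset F$. Each $W_+$ is invariant under $S$ and $a$. We extend $W_-$ to $t<0$ by parallel transport, and put $W(t)=G(t)W_+$ for $t>0$, with $G$ as in \eqref{normal}.
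\par
If $m=0$, then $\phi(0^-)-\phi(0^+)=|\pi v|^2-|w\pi|^2$, and $|v|=|w|$ because $\tr h=0$. For each member of the chain either $w\pi=0$ or $\pi v=v$, so this difference is nonnegative, and hence zero. Taking $W_\pm=F$ gives $v=w=0$. The solution splits into pieces of rank one and vanishes.
\par
If $m\geq1$, let $\pi_0$ be the orthogonal projection onto $W_+$. For small $t>0$ we have $\pi-\pi_0=O(t)$, and this difference is off-diagonal with respect to $\pi_0$ up to $O(t^2)$. Since $a$ commutes with $\pi_0$ and $\tr\pi_0a=0$, it follows that $\tr\pi a=O(t^2)$. As $h-2a/t$ is bounded, $\phi(0^+)=\lim_{t\to0^+}\tr\pi_0h$. The upper-left block of $h$ tends to $h(0^-)$, and the trace of the lower-right block tends to $0$, because $\tr h=0$ on both sides. Hence $\phi(0^+)=\phi(0^-)$.
\par
The solution therefore splits into pieces of rank one, which vanish, and a piece of rank $m$ on $(0,\infty)$. The latter has the form $G\cdot(a/t,t^{-a}Dt^a)$ with $G(0)=1$. The only nilpotent element of the regular Slodowy slice is $b$, so that $D=b$ and this piece is a complex gauge transform of the model solution. By Donaldson's convexity lemma \cite{Don}, if $G$ takes one solution of \eqref{Nahm} to another, then the logarithms of the largest eigenvalues of $G^\ast G$ and of $(G^\ast G)^{-1}$ are convex. Here they vanish at $t=0$, and their slopes are $O(1/t)$, because $|h|=O(1/t)$ for both solutions. Hence they are nonpositive, and $G$ is unitary.
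\end{proof}

\begin{proof}[Proof of Proposition \ref{compact}] The space $Q$ is locally compact, being the quotient by a compact group of a closed subset of a finite-dimensional manifold. The subset in question is closed. For $x\in Q$ and $0<\lambda\leq1$, let $x^\lambda\in Q$ be obtained by restricting $x$ to $[-\lambda,\lambda]$ and rescaling. The bound $|T|\leq C/|t|$ is preserved. The path $\lambda\mapsto x^\lambda$ is continuous, and it tends to $o$ as $\lambda\to0$, since the difference from $o$ tends to zero in $L^2$.
\par
Let $V$ be a compact neighbourhood of $o$, and let $x_j$ be a sequence satisfying the bound. Let $\lambda_j\in(0,1]$ be the largest number such that $x_j^\lambda\in V$ for all $\lambda\leq\lambda_j$. After passing to a subsequence, $\lambda_j$ converges and $x_j^{\lambda_j}$ converges to some $x_\infty\in V$. The rescaled solutions are in fact defined for $|t|\leq1/\lambda_j$ and are uniformly bounded for $|t|\geq1$. In the gauge $T_0=0$ they therefore converge there as well, uniformly on bounded intervals.
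\par
If $\lim\lambda_j>0$, this means that $x_j$ converges in $Q$. If $\lim\lambda_j=0$, then $x_\infty$ lies on the boundary of $V$, and extends to a solution on $\oR$ with $|T|\leq C/|t|$. Lemma \ref{bubble} gives $x_\infty=o$, a contradiction.
\end{proof}

\end{document}
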